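\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{observ}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bal}{\mathrm{bal}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\hd}[1]{\lfloor #1\rfloor}
\newcommand{\test}[1]{\langle #1\rangle}

\title{DPDA Language Equivalence in Doubly Exponential Time
via First-Order Grammars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that language equivalence of deterministic pushdown automata is
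decidable in doubly exponential time. The previous upper bound, due to
Stirling and made explicit by Jan\v{c}ar, is a tower of exponentials.
The proof deals with trace equivalence of deterministic first-order
grammars. It also shows that nonequivalent terms are separated by a word
of at most triply exponential length.
\end{abstract}

\section{Introduction}

The equivalence problem for deterministic pushdown automata (dpda) goes
back to Ginsburg and Greibach~\cite{GG}. S\'enizergues~\cite{Sen01}
proved it decidable, and Stirling simplified the proof~\cite{Sti01} and
then obtained a primitive recursive bound~\cite{Sti02}.
Jan\v{c}ar~\cite{Jan10} recast the problem as trace equivalence of
deterministic first-order grammars. He bounded the length of a shortest
separating word, and hence the running time, by a tower of exponentials
whose height is elementary in the input size; see also~\cite{Jan14}.

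To our knowledge, membership in TOWER has remained the best upper bound,
and P-hardness the best lower bound; cf.\ the table in~\cite{JS}.
Much better bounds are known for subclasses, such as one-counter
automata~\cite{BGJ} and automata with a fixed number of
turns~\cite{Sen03}. For nondeterministic first-order grammars,
bisimilarity is Ackermann-complete~\cite{Jan14,JS}. We prove that the
deterministic problem is elementary.

\begin{theorem}\label{th:main}
Given a deterministic first-order grammar and two regular ground terms,
of total size $n$, one can decide in deterministic time
$2^{2^{\poly(n)}}$ whether the terms are trace equivalent. If they are
not, the algorithm computes the length of a shortest word that just one
of them can perform. This length is at most $2^{2^{2^{\poly(n)}}}$.
\end{theorem}

Dpda language equivalence reduces in polynomial time to this problem,
when terms are presented by graphs~\cite[Appendix~1]{Jan10}. This
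reduction is the only result that we use without proof.

\begin{cor}
Language equivalence of dpda is in \textup{2-EXPTIME}.
\end{cor}

We now sketch the ideas, starting with those taken from earlier work.
The first is \emph{balancing}~\cite{Sen01,Sti01}, which we use in the
form given in~\cite{Jan10}: the arguments of one term are replaced with
terms reachable from the other. The second is to view a balanced pair as
a pair of terms with variables, and to derive equations for these
variables. Each equation removes a degree of freedom, so there cannot be
many of them. This underlies all the cited decidability proofs. We
organize the computation by procedure summaries, as in
interprocedural analysis~\cite{SP}, and we process them in the order of
their costs, as in~\cite{Knu}.

The tower in~\cite{Sti02,Jan10} arises because each eliminated variable
costs a pigeonhole argument over all contexts of a certain size. We
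count only the contexts that are really derived. A balanced pair with
variables is a \emph{goal}, and each goal derives few equations. An
equation relates a variable to a stack, possibly a very long one, and is
returned to all places where the goal was called. The returned stack
remembers its equation. When we later balance inside this stack, the new
goal has the equation as a \emph{hypothesis}, and therefore a higher
\emph{rank}. The number of goals of the next rank is thus governed by
the total \emph{length} of the stacks produced so far. So one rank costs
a polynomial instead of an exponential.

There are exponentially many ranks, since balancing can look
exponentially deep into a variable, and this would give a triply
exponential algorithm. We save one exponential by showing that only
polynomially many ranks involve long concatenations of earlier stacks.
The obstacle is a variable that stays near the root of a growing term,
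which corresponds to a long sequence of $\eps$-steps of a dpda. Such a
variable is not renamed in a call; it stays with the goal that
introduced it.

Section~\ref{sec:def} collects simple facts. Section~\ref{sec:proc}
describes the procedure and proves it sound, Section~\ref{sec:compl}
proves it complete, and Section~\ref{sec:bound} bounds its running time.

\section{Basic definitions and simple facts}\label{sec:def}

\subsubsection*{Grammars and separating words}

A \emph{deterministic first-order grammar} has finitely many ranked
\emph{nonterminals} and a finite nonempty set of \emph{actions}. For
each nonterminal $X$ of arity $k$ and each action $a$ it has at most one
rule $X(x_1,\dots,x_k)\xrightarrow{a}E$, where $E$ is a finite term with
variables among $x_1,\dots,x_k$. Rules are applied at the root only.
Ground terms are \emph{trace equivalent} if they can perform the same
words. The input consists of a grammar and regular ground terms
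$T_0,U_0$, where all terms may be presented by finite graphs. Its size
is $n$, and ``exponential'' means at most $2^{\poly(n)}$.

We make three polynomial-time transformations.
\begin{enumerate}
\item Each node of the graphs of $T_0,U_0$ becomes a nullary
nonterminal. Its rules are those of its label, with the successor nodes
substituted for the variables. From now on all terms are finite.
\item We add a nullary nonterminal $\bot$, and give every missing rule,
including those for $\bot$, the right-hand side $\bot$.
\item We delete the $l$-th argument of $X$ everywhere if no word leads
from $X(x_1,\dots,x_k)$ to $x_l$. These arguments are found by a
fixed-point computation, and they do not affect behaviour. (This is the
normal form of~\cite{Jan10}.)
\end{enumerate}
We write $E/w$ for the term reached from $E$ by the word $w$. If $E/u$
is a variable $y$, we say that $u$ \emph{exposes} $y$, and we let $E/us$
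be the formal expression $y/s$; here $y/\eps=y$. A substitution $\sigma$
maps $y/s$ to $(y\sigma)/s$, so $(E/w)\sigma=(E\sigma)/w$. Substitutions
are composed from left to right. One action decreases the least depth of
a variable in a term by at most one. Every variable $x_l$ occurring in
$E$ can be exposed, and $\|E\|_l$ is the least length of a word that
does so.

A word $w$ \emph{separates} ground terms $T,U$ if exactly one of $T/w$
and $U/w$ is $\bot$. Let $d(T,U)$ be the least length of such a word, or
$\omega$ if there is none. Our task is to compute $d_0=d(T_0,U_0)$.
``Least word'' refers to the order by length, with ties broken
lexicographically. The following facts are immediate.

\begin{observ}\label{ob:dist}\hfill
\begin{enumerate}
\item $d(T/u,U/u)+|u|\geq d(T,U)$. If $uv$ is the least word separating
$T,U$, then $v$ is the least word separating $T/u,U/u$.
\item $d(T',U)\geq\min\{d(T',T),d(T,U)\}$. If $d(T',T)>d(T,U)$, then
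$(T,U)$ and $(T',U)$ have the same shortest separating words.
\item The words separating $E\sigma,E\sigma'$ are the words $uv$ where
$u$ exposes some $x_l$ in $E$ and $v$ separates $x_l\sigma,x_l\sigma'$.
Hence $d(E\sigma,E\sigma')=\min_l\,(\|E\|_l+d(x_l\sigma,x_l\sigma'))$,
over the $x_l$ occurring in $E$.
\end{enumerate}
\end{observ}

\subsubsection*{Sink words and balancing}

The \emph{sink word} $w_{X,l}$ is the least word exposing $x_l$ in
$X(x_1,\dots,x_k)$. For a position $\pi$ in a term, $w_\pi$ is the
concatenation of the sink words along the path from the root to $\pi$.
For a ground term $U$ we put
\[
\bal(X,U)=\big(X(U/w_{X,1},\dots,U/w_{X,k}),\ U\big).
\]

\begin{prop}\label{pr:bal}
For ground terms $T=X(T_1,\dots,T_k)$ and $U$,
\[
d(T,U)=\min\Big\{d(\bal(X,U)),\ \min_l\big(|w_{X,l}|+d(T_l,U/w_{X,l})\big)\Big\}.
\]
If $d(\bal(X,U))>d(T,U)$, then the least word separating $T,U$ begins
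with a sink word of $X$.
\end{prop}

\begin{proof}
Let $\bal(X,U)=(T',U)$. By Observation~\ref{ob:dist}(3) the inner
minimum is $d(T,T')$, and by (1) it is at least $d(T,U)$. The equality
now follows from (2). If $d(T',U)>d(T,U)$, then $(T,U)$ and $(T,T')$
have the same least separating word, which begins with a sink word by
(3).
\end{proof}

\begin{prop}\label{pr:unfold}
If exactly one of $X$ and $U$ is $\bot$, then $d(\bal(X,U))=0$.
Otherwise $d(\bal(X,U))$ is the minimum of the following numbers, where
$a$ is an action, $\pi$ is a position in the right-hand side of the rule
for $X$ and $a$, and $u=aw_\pi$:
\[
\begin{array}{ll}
|u|+d(\bal(Z,U/u)) & \text{if the nonterminal $Z$ is at $\pi$},\\[2pt]
|u|+d(U/w_{X,l},\,U/u) & \text{if the variable $x_l$ is at $\pi$}.
\end{array}
\]
\end{prop}

\begin{proof}
Perform one action, and apply Proposition~\ref{pr:bal} from the root of
the right-hand side downwards.
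\end{proof}

\subsubsection*{Some sets of exponential size}

Let $m\geq1$ bound the arities. Let $\calF$ consist of $x_1,\dots,x_m$,
$\bot$, $T_0$, $U_0$ and all subterms of right-hand sides. Let $h\geq1$
bound the depths of the terms in $\calF$. Let $c$ be the number of sink
words, and let $M=(h+1)^c$.

\begin{observ}\label{ob:sink}
Sink words have length at most $M$. If $w$ is a proper prefix of a sink
word of $X$, then $X(x_1,\dots,x_k)/w$ has depth at most $hc$.
\end{observ}

\begin{proof}
Order the pairs $(X,l)$ by $|w_{X,l}|$. A shortest exposing word for the
$j$-th pair consists of an action and at most $h$ shortest exposing
words for earlier pairs, which follow a branch of a right-hand side. By
induction, its length is at most $(h+1)^j$, and its proper prefixes lead
to terms of depth at most $hj$.
\end{proof}

Let $\calS$ be the set of all factors of the words $aw_1\cdots w_k$,
where $a$ is an action, the $w_j$ are sink words, and $k\leq h(c+1)+1$.
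Let $L$ be the maximal length of a word in $\calS$. Let $\calK$ be the
set of nonvariable subterms of those $F/s$, for $F\in\calF$ and
$s\in\calS$, that are terms. A \emph{form} is a pair $(K,w)$ where
$K\in\calK$, and $w$ is empty or a proper prefix of a sink word of the
root of $K$. We put
\[
D=L+M\cdot\big(1+\text{the maximal depth of a term in }\calK\big).
\]
A term $F/s$ has at most $(|s|+1)|\calF|$ distinct subterms. Hence
$|\calS|$, $L$, $|\calK|$, $D$ and the number of forms are exponential.
All these objects can be computed by brute force in doubly exponential
time.

\subsubsection*{Stacks, floors and heads}

A \emph{stack symbol} is a tuple $A\in\calF^m$, viewed as the
substitution $x_l\mapsto A_l$. A word of stack symbols, with its top on
the left, is viewed as their composition. The terms $F\alpha$ with
$F\in\calF$ and $|\alpha|\leq k$ are closed under taking subterms, and
an action increases $k$ by at most one. So for each form $(K,w)$ we can
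fix a presentation $K/w=F\alpha$ where $F\in\calF$ is not a variable and
$|\alpha|\leq L+M$.

We use further variables $y^i_l$, for $1\leq i\leq m+1$ and
$1\leq l\leq m$, and call $i$ the \emph{grade} of $y^i_l$. A
\emph{floor of grade} $i\geq1$ is an $m$-tuple of variables of grades at
most $i$, labelled with $i$. The floor of grade $0$ is
$(\bot,\dots,\bot)$. Floors are also viewed as substitutions for
$x_1,\dots,x_m$. A \emph{stack} $\gamma$ is a word of stack symbols
followed by a floor, on which it \emph{stands}. Its \emph{components}
are the terms $x_1\gamma,\dots,x_m\gamma$.

The next definition describes how a stack is abstracted to variables.

\begin{defn}
For a stack $\gamma$, let $i\geq1$ be least such that no component of
$\gamma$ is a variable of grade $i$; thus $i\leq m+1$. Then $\fl(\gamma)$
is the floor of grade $i$ whose $l$-th entry is $x_l\gamma$ if this is a
variable of grade less than $i$, and $y^i_l$ otherwise. The substitution
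$\mu_\gamma$ maps each $y^i_l$ to $x_l\gamma$ and fixes the other
variables. Thus $x_l\,\fl(\gamma)\,\mu_\gamma=x_l\gamma$.
\end{defn}

\begin{observ}\label{ob:floor}
Let $b=\fl(\gamma)$ have grade $i$, and let $\rho$ be a word of stack
symbols. If $\fl(\rho b)$ has grade at most $i$, then
$\fl(\rho\gamma)=\fl(\rho b)$.
\end{observ}

Indeed, $\mu_\gamma$ fixes the variables of grade less than $i$, and it
maps no grade-$i$ variable of $b$ to a variable of grade at most $i$.

A \emph{head} is either a \emph{leaf} $y/s$, where $y=y^i_l$ and
$s\in\calS$, or a \emph{proper head} $(K,w,\gamma)$, where $(K,w)$ is a
form and $\gamma$ is a stack. The leaf has grade $i$. The proper head
denotes the term $(K/w)\gamma$.

For $F\in\calF$ and $s\in\calS$ we define a head $\hd{F\gamma/s}$ that
denotes $(F\gamma)/s$. If $F/s$ is a nonvariable term, it is
$(F/s,\eps,\gamma)$. Otherwise $F/s=x_l/s'$. Then it is
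$\hd{A_l\gamma'/s'}$ if $\gamma=A\gamma'$, and it is the leaf $b_l/s'$
if $\gamma$ is just a floor $b$ (for grade $0$ we take
$(\bot,\eps,b)$). We omit $/s$ when $s=\eps$.

Let $K=X(K_1,\dots,K_k)$. The \emph{$a$-successor} of $(K,w,\gamma)$ is
\begin{itemize}
\item $(K,wa,\gamma)$, if $wa$ is a proper prefix of a sink word of $X$;
\item $(K_l,\eps,\gamma)$, if $wa=w_{X,l}$ and $K_l$ is not a variable;
\item $\hd{K_l\gamma}$, if $wa=w_{X,l}$ and $K_l$ is a variable.
\end{itemize}
Otherwise it is undefined. A proper head may carry a \emph{tag} $(y,u)$,
where $y$ is a variable and $u$ is a word. Its $a$-successor then
carries $(y,ua)$ in the first two cases, and no tag in the third. Tags
do not affect what a head denotes.

\section{A saturation procedure and its soundness}\label{sec:proc}

\subsubsection*{Goals, items and equations}

An \emph{item} is an unordered \emph{pair} of heads, or a \emph{test}
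$\test{X,H}$ where $X$ is a nonterminal and $H$ is an untagged head.
Under a ground substitution $\sigma$, an item $I$ denotes a pair
$I\sigma$ of ground terms; for a test it is $\bal(X,H\sigma)$.

The procedure builds a tree of \emph{goals}. The root has grade $0$, the
floor of grade $0$, and start time $0$. Any other goal $P$ has a grade
$i\geq1$, an \emph{owner} of grade $i-1$ (its parent in the tree), a
floor of grade $i$, a \emph{start time} $t(P)$, a \emph{main test}, a
list of \emph{hypotheses}, and a \emph{rank} $(-i,p,q)$. Ranks are
ordered lexicographically. By $P_j$ we denote the ancestor of $P$ of
grade $j$, including $P_i=P$.

A goal $P$ collects items, \emph{equations} and \emph{results}, each
with a \emph{time}, which is a natural number. Their stacks stand on
floors of the goals $P_j$. An equation is a pair consisting of a leaf
and a proper head. It has the grade of its goal, a rank, and a
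\emph{block}, which is a word of stack symbols. Hypotheses are equations
of earlier goals.

Stacks are marked. A stack has the shape $\delta_k\cdots\delta_1\gamma_0$,
where $\gamma_0$ is the unmarked \emph{plain part}, and each
\emph{piece} $\delta_j$ is a nonempty suffix of the block of an equation
and is marked with that equation. A piece has the grade and rank of its
equation. Removing symbols from the top of a stack keeps the marks on
what remains.

\begin{defn}
A \emph{crossing of grade $i$} is a pair $(z,(K,w,\gamma))$ without
tags, where $z$ is a leaf of grade $i$ and $\gamma$ stands on a floor of
grade at least $i$. Its \emph{key} is $(z,K,w)$. It is \emph{major} if
$z$ is a variable, $K\in\calF$, and $\gamma$ has at least $D+2$ pieces
of grade $i$. Otherwise it is \emph{minor}.
\end{defn}

A \emph{call} from $P$ to $Q$ has a \emph{delay} and a \emph{base}
$\gamma$. The base is a stack on the floor of $P$, and $\fl(\gamma)$ is
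the floor of $Q$. The \emph{lift} $I^\uparrow$ of an item $I$ of $Q$
along the call is obtained as follows. In each stack standing on the
floor of $Q$, this floor is replaced with $\gamma$. Each leaf $y^i_l/s$,
where $i$ is the grade of $Q$, is replaced with $\hd{x_l\gamma/s}$.
Other heads are unchanged. Thus $I^\uparrow\sigma=I\mu_\gamma\sigma$.

\subsubsection*{The rules}

Initially the root has the pair $(\hd{T_0b},\hd{U_0b})$ at time $0$,
where $b$ is its floor. The procedure repeatedly takes an unprocessed
item with the least time, over all goals, and processes it by the rules
below. An item added to a goal several times keeps its least time and is
processed once. If no unprocessed item is left, the output is $\omega$.
Let $I$ be an item of $P$ with time $t$.

\begin{enumerate}
\item (Advance) $I$ is a pair of proper heads. For each of them that has
the shape $(K,\eps,\gamma)$, add $\test{X,H}$ at time $t$, where $X$ is
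the root of $K$ and $H$ is the other head without its tag. For each
action $a$ such that both $a$-successors are defined, add their pair at
time $t+1$.

\item (Call) $I=\test{X,(K,w,\gamma)}$ and $\gamma$ stands on the floor
of $P$. If $\gamma$ has a piece, write $\gamma=\delta\gamma'$, where
$\delta$ is the top piece, and let $e$ be its equation. Otherwise let
$\delta=\eps$ and $\gamma'=\gamma$; there is then no $e$. Let
$b=\fl(\gamma')$ have grade $i$. Record a call with base $\gamma'$ and
delay $t-t(Q)$ from $P$ to the unique goal $Q$ named
\[
(P_{i-1},\,b,\,e,\,\delta,\,X,\,K,\,w).
\]
If $Q$ does not exist yet, this is its \emph{first call}. We then create
$Q$ with owner $P_{i-1}$, floor $b$, start time $t$ and main test
$\test{X,(K,w,\delta b)}$, and apply rule~3. If there is no $e$, then
$Q$ has rank $(-i,0,0)$ and no hypotheses. Otherwise $Q$ has the rank of
$e$, the goal of $e$ is the \emph{predecessor} $Q^-$ of $Q$, and the
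hypotheses of $Q$ are $e$ and those of $Q^-$.

\item (Start) Continuing rule~2, let $K/w=F\alpha$ be the fixed
presentation. The \emph{initial stack} of $Q$ is $\beta=\alpha\delta b$,
without marks. If exactly one of $X,F$ is $\bot$, stop with output $t$.
Otherwise, for all $a$, $\pi$ and $u=aw_\pi$ as in
Proposition~\ref{pr:unfold}, add to $Q$ at time $t+|u|$ the respective
item
\[
\test{Z,\hd{F\beta/u}}\qquad\text{or}\qquad
(\hd{F\beta/w_{X,l}},\hd{F\beta/u}).
\]

\item (Borrow) $I=(y,H)$ is a major crossing of grade $i$, and $P_i$ has
a major hypothesis $(y,(K,w,\gamma))$. Add at time $t$ the pair of $H$
and the head $(K/w,\eps,\gamma)$ tagged with $(y,\eps)$.

\item (Hand back) $I$ consists of a leaf $z$ and a head tagged with
$(y,u)$. Add $(y/u,z)$ at time $t$.

\item (Eliminate) $I=(z,(K,w,\gamma))$ is a crossing of grade $i$, and
rule~4 does not apply. If $P_i$ has no equation and no hypothesis with
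the key of $I$, create an equation by rule~7. Now let
$(z,(K,w,\gamma^*))$ be the equation or hypothesis of $P_i$ with this
key. For each $x_l$ occurring in $K/w$, add
$(\hd{x_l\gamma^*},\hd{x_l\gamma})$ to $P$ at time $t+\|K/w\|_l$.

\item (New equation) Continuing rule~6, lift $I$ along first calls until
$P_i$ is reached, and erase the marks of all pieces of grade greater
than $i$. This gives a new equation $e=(z,(K,w,\gamma^*))$ of $P_i$,
with time $t(e)=t$. It is called major or minor as $I$ is. If $P_i$ has
rank $(-i,p,q)$, then $e$ has rank
\[
(-i,p+1,0)\ \text{ if it is major},\qquad
(-i,p,q+1)\ \text{ if it is minor}.
\]
The block of $e$ is the bottom part of $\gamma^*$ formed by the plain
part and the pieces of rank less than that of $e$. Take a copy of $e$ in
which this part, if nonempty, is marked as a single piece of $e$. The
copy is a result of $P_i$ with time $t$.

\item (Return) In all other cases $I$ is a result of $P$ with time $t$.
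\end{enumerate}
Moreover, whenever there are a call from $P$ to $Q$ with delay $\Delta$
and a result $I$ of $Q$ with time $t$, whichever came first,
$I^\uparrow$ is added to $P$ at time $t+\Delta$.

A result of rule~8 has no stack on the floor of its goal, and the root
has no results. In rule~4 we have $K\in\calF$, so $K/w\in\calK$, and
this term has depth at most $h(c+1)$ by Observation~\ref{ob:sink}. The
word of a tag follows a branch of this term by sink words, so it belongs
to $\calS$. The next two statements show, among other things, that
rule~7 is well defined.

\emph{Remark.} Rules~4 and~5 serve only the complexity bound. Rule~4
ensures that a goal has at most $m$ major hypotheses. Rule~5 prevents
forms outside our finite set from arising when rule~4 is used
repeatedly.

A \emph{chain} to $P$ is a sequence of calls leading from the root to
$P$.

\begin{observ}\label{ob:chain}\hfill
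\begin{enumerate}
\item The times of the processed items do not decrease. Delays are
nonnegative, and first calls have delay $0$. The items of a goal $P$
other than the root have times greater than $t(P)$, and greater than
$t(P)+|u|$ if they contain a tag $(y,u)$.
\item On any chain to $P$, the last goal of grade at most $i$ is $P_i$.
The first calls form a chain to each goal.
\item Each variable of grade at most $i$ in the floor of $P$ occurs in
the floor of $P_i$.
\end{enumerate}
\end{observ}

\begin{proof}
No rule adds an item with a time below the current one. In particular, a
result of $Q$ has time at least $t(Q)$, so its lift is not earlier than
the call. This gives (1). In a call from $P$ to a goal $Q$ of grade $j$,
the proper ancestors of $Q$ are $P_0,\dots,P_{j-1}$, and the variables
of grade less than $j$ in the floor of $Q$ occur in the floor of $P$.
Following a chain backwards gives (2) and (3).
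\end{proof}

\begin{prop}\label{pr:shape}
Each stack in an item or equation of $P$ has the following properties.
\begin{enumerate}
\item[(a)] Going upwards, the ranks of the pieces do not decrease. Of
two pieces of equal rank, the upper one has an equation created strictly
earlier. So the pieces have distinct equations, and their grades do not
increase.
\item[(b)] If a piece lies on the stack $\gamma'$, then the goal of its
equation has floor $\fl(\gamma')$ and owner $P_{i-1}$, where $i$ is the
grade of $\fl(\gamma')$.
\item[(c)] If a piece lies directly on a piece $\delta$ of the same
grade $i$, and $b$ is the floor of the goal of $\delta$, then no
component of $\delta b$ is a variable of grade $i$.
\end{enumerate}
In particular, a goal has the same owner and floor as its predecessor.
\end{prop}

\begin{proof}
We use induction along the run. The properties pass to suffixes, and
initial stacks have no pieces. The stack of an equation or hypothesis of
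$P_i$ has pieces of grades at most $i$ only, so it keeps the properties
when used in $P$.

By (a), the pieces in the base of a call to $Q$ have ranks at most that
of $Q$, and hence grades at least that of $Q$. So in rule~7 all pieces
of the appended bases lose their marks. The remaining pieces are the top
pieces of $\gamma$. They keep (a) and (c), and they keep (b) by
Observation~\ref{ob:floor}.

It remains to consider the lift of the result for an equation $e$ of $Q$
along a call with base $\gamma'$. The pieces of the result have ranks at
least that of $e$, which exceeds that of $Q$, and $e$ was created after
the equations of the other pieces of the result. This gives (a).
Property (b) holds for the piece of $e$ since $Q$ has floor
$\fl(\gamma')$, and for the pieces above it by
Observation~\ref{ob:floor}. For (c) there are two new adjacencies. If
the lower piece is that of $e$, apply (b) to the stack of $e$. If the
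lower piece is the top piece of $\gamma'$, then the common grade must be
that of $Q$. A piece of this grade already lay on it in the calling
test, so (c) holds by induction.
\end{proof}

\subsubsection*{Soundness}

For a ground substitution $\sigma$ we define $\val(P,\sigma)$ by
induction on the order of creation. For the root it is $d_0$. For any
other goal $P$, with main test $I_P$ and owner $O$, it is the minimum of
\[
d(I_P\sigma)+t(P),\qquad \val(O,\sigma),\qquad
\val(P^-,\sigma)+t(P)-t(e).
\]
The third number is present only if $P$ has a predecessor, and $e$ is
then the equation in the name of $P$. The value depends only on the
variables of grades up to that of $P$.

\begin{defn}
An item $I$ is \emph{valid in $P$ at time $t$} if for all ground
$\sigma$:
\begin{enumerate}
\item[(V1)] $d(I\sigma)+t\geq\val(P,\sigma)$;
\item[(V2)] $\val(Q,\mu_{\gamma'}\sigma)+t-t(e)\geq\val(P,\sigma)$
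whenever $I$ has a piece of an equation $e$ of a goal $Q$ lying on a
stack $\gamma'$.
\end{enumerate}
\end{defn}

Validity is preserved when $t$ increases.

\begin{prop}\label{pr:valid}
All items and equations are valid in their goals at their times.
Moreover, for all ground $\sigma$:
\begin{enumerate}
\item[(C)] a call from $P$ to $Q$ with base $\gamma'$ and delay $\Delta$
satisfies $\val(Q,\mu_{\gamma'}\sigma)+\Delta\geq\val(P,\sigma)$;
\item[(H)] a hypothesis $(z,H)$ of $P_i$ satisfies
$d(z\sigma/u,H\sigma/u)+t\geq\val(P,\sigma)+1$ for all words $u$ and all
$t>t(P)+|u|$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction along the run. The initial pair is valid.

We first consider the equations and hypotheses available to $P$. Since
$\val(P_i,\sigma)\geq\val(P,\sigma)$, an equation of $P_i$ is valid in
$P$ at its own time, and hence at the current time. By the third number
in the definition of $\val$, whatever is valid in $P_i^-$ at time $t(e)$
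is valid in $P_i$ at time $t(P_i)$. As $t(P_i^-)\leq t(e)$, induction
over predecessors shows that all hypotheses of $P_i$ are valid in $P_i$
at time $t(P_i)$. So they are valid in $P$ at time $t(P)$, and (H)
follows from Observation~\ref{ob:dist}(1).

For (C), we check the three numbers defining
$\val(Q,\mu_{\gamma'}\sigma)$. For the first we use (V1) for the calling
test, which denotes under $\sigma$ what the main test of $Q$ denotes
under $\mu_{\gamma'}\sigma$. For the second, the owner of $Q$ is some
$P_j$, whose variables $\mu_{\gamma'}$ fixes, and $\Delta\geq0$. For the
third we use (V2) for the top piece of the calling test.

Now let $I$ be valid in $Q$ at time $t$, and lift it along this call.
By (C), $I^\uparrow$ satisfies (V1) in $P$ at time $t+\Delta$. In the
same way (V2) is inherited by the pieces of $I$ whose grade is at most
that of $Q$. The pieces of the base satisfy (V2), since $t+\Delta$ is at
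least the time of the calling test. As first calls have delay $0$, this
shows that a new equation is valid. For the lift of a result, only the
new piece of rule~7 remains, and (V2) for this piece is exactly (C).

The other rules use only suffixes of stacks of valid items, equations
and hypotheses, or stacks without pieces. So they preserve (V2).
Condition (V1) follows for Advance from Proposition~\ref{pr:bal} and
Observation~\ref{ob:dist}(1), for Start from
Proposition~\ref{pr:unfold}, for Borrow from
Observation~\ref{ob:dist}(2), and for Eliminate from
Observation~\ref{ob:dist}(2,3). A head tagged with $(y,u)$ denotes
$H/u$, where $(y,H)$ is the borrowed hypothesis. So (V1) for Hand back
follows from (H) and Observations~\ref{ob:chain}(1)
and~\ref{ob:dist}(2).
\end{proof}

A chain determines a ground substitution $\sigma$ and a total delay
$\Delta$. For the empty chain, $\sigma$ maps all variables to $\bot$ and
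$\Delta=0$. A further call with base $\gamma'$ changes $\sigma$ to
$\mu_{\gamma'}\sigma$ and adds its delay to $\Delta$. By (C), a chain to
$P$ satisfies $\val(P,\sigma)+\Delta\geq d_0$. Hence each item or
equation $I$ of $P$ with time $t$ satisfies
\begin{equation}\label{eq:sound}
d(I\sigma)+t+\Delta\geq d_0 .
\end{equation}

\begin{lemma}[Soundness]\label{lem:sound}
If the procedure outputs a number $t$, then $d_0\leq t$.
\end{lemma}

\begin{proof}
The procedure stops while processing a test $I$ at time $t$, and
$d(I\sigma)=0$ for all $\sigma$. Apply~\eqref{eq:sound} to the chain of
first calls.
\end{proof}

\section{Completeness of the procedure}\label{sec:compl}

We use here that the procedure terminates, which is proved independently
in Section~\ref{sec:bound}.

\begin{lemma}[Completeness]\label{lem:compl}
If $d_0<\omega$, then the procedure outputs a number $t\leq d_0$.
\end{lemma}

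\begin{proof}
Suppose not. Then all items with times at most $d_0$ are processed
without stopping. Consider a chain to $P$, with its $\sigma$ and
$\Delta$, and an item $I$ of $P$ with time $t$. We call $I$
\emph{critical} for the chain if
\begin{enumerate}
\item[(i)] $d(I\sigma)+t+\Delta=d_0$, and
\item[(ii)] if $I$ is a pair and $v$ is the least word separating
$I\sigma$, then for each head $(K,w,\gamma)$ of $I$ with $w\neq\eps$,
the word $wv$ begins with a sink word of the root of $K$.
\end{enumerate}
A critical item has time at most $d_0$, so it is processed. If a rule
adds an item at a time satisfying (i), then by~\eqref{eq:sound} the item
is never added at an earlier time.

The initial pair is critical for the empty chain. Choose a chain and a
critical item $I$ with $d(I\sigma)$ least and, subject to this, with the
chain shortest. We show that no rule can apply to any such minimal
choice.

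\emph{Return.} The lift of $I$ along the last call of the chain denotes
the same ground pair. Its new proper heads have $w=\eps$. So it is
critical for a shorter chain, a contradiction.

\emph{Call.} Extend the chain by the call of $I$. The main test of the
called goal $Q$ satisfies (i) for the extended chain at time $t(Q)$. The
procedure did not stop at the start of $Q$. By
Proposition~\ref{pr:unfold}, an item added by Start satisfies (i) with a
smaller distance. Its proper heads have $w=\eps$, so it is critical, a
contradiction.

\emph{Advance.} If an added test has distance $d(I\sigma)$, it is
another minimal choice, which the previous cases exclude. So by
Proposition~\ref{pr:bal}, the condition in (ii) holds also for the heads
with $w=\eps$. Hence $v=av'$, and both $a$-successors are defined. The
least word separating them is $v'$, so their pair is critical with a
smaller distance, a contradiction.

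For the remaining cases we note that (H) and (i) give
\begin{equation}\label{eq:strict}
d(z\sigma/u,H\sigma/u)>d(I\sigma)
\end{equation}
for each hypothesis $(z,H)$ of a goal $P_i$, whenever $t>t(P)+|u|$. By
Observation~\ref{ob:chain}(1) this applies to $u=\eps$, and to the word
$u$ of a tag in $I$.

\emph{Borrow and Hand back.} By~\eqref{eq:strict} and
Observation~\ref{ob:dist}(2), the added pair has the same least
separating word as $I$. Its new head is a leaf or has $w=\eps$. So it is
another minimal choice. It is subject to Advance or Return,
respectively, and these cases were excluded.

\emph{Eliminate.} Let $I=(z,H)$, and let $e=(z,H^*)$ be the equation or
hypothesis of $P_i$ that is used. By the validity of $e$ at time $t$ we
have $d(H^*\sigma,H\sigma)\geq d(I\sigma)$. Suppose that equality holds.
By Observation~\ref{ob:dist}(3), one of the added pairs satisfies (i).
Its distance is smaller, since $K/w$ is not a variable, and its proper
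heads have $w=\eps$. This is a contradiction.

So the inequality is strict, and $e\sigma$ has the same least separating
word as $I\sigma$. By~\eqref{eq:strict}, $e$ is not a hypothesis. Thus
it is an equation of $P_i$ with $t(e)\leq t$. It satisfies (ii), because
$H^*$ and $H$ have the same form. Take the prefix of the chain up to its
last goal of grade at most $i$, which is $P_i$. This prefix is nonempty,
gives the same values to the variables of grade at most $i$, and has
total delay at most $\Delta$. By~\eqref{eq:sound}, $e$ satisfies (i) for
this prefix. The lift of its result along the last call of the prefix is
then critical, with the same distance and a shorter chain. This is the
final contradiction.
\end{proof}

\section{A complexity bound}\label{sec:bound}

All bounds in this section hold at every moment of the run, so they also
prove termination.

\subsubsection*{Minor crossings have few pieces}

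\begin{prop}\label{pr:thick}
If a stack $\gamma$ has $k$ pieces of grade $i$, then all occurrences of
variables of grade at least $i$ in its components have depth at least
$k-1$.
\end{prop}

\begin{proof}
By Proposition~\ref{pr:shape}(a) these pieces are consecutive. Let them
be $\delta_1,\dots,\delta_k$ from the bottom, let $\gamma_0$ be the
stack below $\delta_1$, and let $\gamma_j=\delta_j\gamma_{j-1}$. The
components of $\gamma_j$ arise from those of
$\delta_j\,\fl(\gamma_{j-1})$ by replacing the variables of grade $i$
with components of $\gamma_{j-1}$. All other variables there have
smaller grades. For $j<k$ the replaced variables have depth at least
$1$, by Proposition~\ref{pr:shape}(b,c). By induction, the variables of
grade at least $i$ have depth at least $k-1$ in the components of
$\gamma_{k-1}$. The components of $\gamma$ are terms over these.
\end{proof}

\begin{prop}\label{pr:minor}
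The stack of a minor crossing of grade $i$ has at most $D+1$ pieces of
grade $i$.
\end{prop}

\begin{proof}
Call a head \emph{settled} if it is a variable, or an untagged proper
head $(K,w,\gamma)$ with $K\in\calF$. If both heads of the crossing $I$
are settled, the claim holds by the definition of minor. So let one of
them be unsettled.

Successors and lifts of settled heads are settled. The initial pair and
the pairs added by Eliminate have two settled heads. Borrow pairs a
tagged head with a settled one, and a successor that loses its tag is
settled. Hence $I$ arises from a pair $I_0$ added by Start or Hand back,
by successor steps, lifts and changes of marks, with one head unsettled
all the way.

There are at most $D-L$ successor steps on this way. None is made while
the unsettled head is a leaf. Once it is a proper head $(K,w,\gamma)$,
within every $M$ steps it either moves to a proper subterm of $K$ or
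becomes settled.

We claim that each pair on the way has the following property, where $j$
is the number of successor steps made so far.
\begin{quote}
There is a stack $\rho$ such that each head denotes $(F\rho)/u$ for some
$F\in\calF$ and some $u$ with $|u|\leq L+j$. The stack of each proper
head is a suffix of $\rho$, disregarding marks.
\end{quote}
If $I_0$ is added by Start, we take the initial stack as $\rho$. Suppose
that $I_0=(y/u,y')$ is added to $P$ by Hand back, and that $y$ has grade
$g$. At the preceding Borrow, the partner of $y$ had at least $D+2$
pieces of grade $g$ and stood on a floor of grade at least $g$. It has
exposed $y'$ by the word $u$, and $|u|\leq L\leq D$. By
Proposition~\ref{pr:thick}, $y'$ has grade less than $g$. By
Observation~\ref{ob:chain}(3), both $y$ and $y'$ occur in the floor of
$P_g$, and we take this floor as $\rho$.

A successor step clearly preserves the property. In a lift along a call
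to a goal on whose floor $\rho$ stands, we replace this floor with the
base of the call. In any other lift $\rho$ stands on a floor of smaller
grade, and the pair does not change. This proves the claim.

Now let $I=(y/s,(K,w,\gamma))$. Then $y$ is exposed in some $F\rho$ by a
word of length at most $D$. So $y$ occurs at depth at most $D$ in a
component of $\rho$, and hence in a component of its suffix $\gamma$.
Proposition~\ref{pr:thick} gives the bound.
\end{proof}

\subsubsection*{Counting goals}

Fix an exponential number $\eta\geq\max\{9,\,m+1,\,D+3\}$ that bounds
all values $\|K/w\|_l$, the numbers of keys and of tags, and the number
of triples consisting of a floor, a nonterminal and a form.

The equations and hypotheses of one goal have distinct keys, so there
are at most $\eta$ of them. By rule~4, the major hypotheses of a goal
have distinct variables, all of the same grade. Hence each rank
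$(-i,p,q)$ satisfies $p\leq m$ and $q\leq\eta$.

The \emph{weight} of a goal is $1$, plus the length of its initial
stack, plus the total length of the blocks of its equations. Let $W(P)$
be the total weight of the proper descendants of $P$.

\begin{prop}\label{pr:weight}
Let $W\geq\eta$, and suppose that $W(Q)\leq W$ for all goals $Q$ owned
by $P$. Then $W(P)\leq W^{15(6\eta^2)^{m+1}}$.
\end{prop}

\begin{proof}
The goals owned by $P$ have a common grade $i$. We write their ranks,
and those of their equations, as $(p,q)$. Put $C=9\eta^2W^2$. Consider
the blocks of those of their equations that have rank at most $(p,q)$.
Let $B_{p,q}$ be the maximum of $C$ and the lengths of these blocks, and
let $\Sigma_{p,q}$ be $C$ plus their total length. Thus
$C\leq B_{p,q}\leq\Sigma_{p,q}$ and $\Sigma_{0,0}=C$.

The name of a goal contains either no piece or a suffix of a block of
its own rank. So $P$ owns at most $\eta\Sigma_{p,q}$ goals of rank at
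most $(p,q)$, and they have at most $\eta^2\Sigma_{p,q}$ equations.

\emph{Plain parts.} Consider a stack on the floor of a goal $Q'$, in an
item of $Q'$ or of a descendant of $Q'$. Its plain part is a suffix of
the initial stack of $Q'$, or of the plain part of an equation or
hypothesis of $Q'$. This follows from the rules, because lifting a
result puts only pieces on the base. Note also that the plain part of an
equation is contained in its block.

Let $Q$ be owned by $P$ and have rank $(p,q)$. If $Q'$ is a proper
descendant of $Q$, the plain parts just described have length at most
$W$. In any stack of an item of $Q$ or its descendants, the pieces of
grade greater than $i$ have total length at most $W$, by
Proposition~\ref{pr:shape}(a,b). Rule~7 forms the stack of a new
equation of $Q$ by concatenating one stack on the floor of $Q$ and at
most $W$ stacks on floors of proper descendants of $Q$. So the new plain
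part is longer than an earlier plain part on the floor of $Q$ by at most
$W+2W^2\leq4W^2$.

The goal $Q$ and its iterated predecessors have at most
$(\eta+1)\eta\leq2\eta^2$ equations in total. Their initial stacks have
length at most $\eta+B_{p,q}$. Hence the plain part of each equation of
$Q$ has length at most
\begin{equation}\label{eq:plain}
\eta+B_{p,q}+8\eta^2W^2\ \leq\ C+B_{p,q}.
\end{equation}

\emph{Minor equations.} An equation of rank $(p,q+1)$ belongs to a goal
of rank $(p,q)$. By Proposition~\ref{pr:minor}, its block consists of
its plain part and at most $D+1$ pieces, all of grade $i$ and of rank at
most $(p,q)$. With~\eqref{eq:plain} we get
\[
B_{p,q+1}\leq(D+3)B_{p,q}\leq\eta B_{p,q},\qquad
\Sigma_{p,q+1}\leq2\eta^2B_{p,q+1}\Sigma_{p,q}.
\]
So $B_{p,\eta}\leq\eta^\eta\,\Sigma_{p,0}$. Since
$\Sigma_{p,0}\geq\eta\geq9$, it follows that
\[
\Sigma_{p,\eta}\leq\big(2\eta^{\eta+2}\Sigma_{p,0}\big)^{\eta}\,\Sigma_{p,0}
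\leq\Sigma_{p,0}^{\,2\eta^2}.
\]

\emph{Major equations.} An equation of rank $(p+1,0)$ belongs to a goal
of rank at most $(p,\eta)$. Its block consists of its plain part and
pieces of distinct equations of rank at most $(p,\eta)$.
By~\eqref{eq:plain} its length is at most $3\Sigma_{p,\eta}$. Therefore
\[
\Sigma_{p+1,0}\leq\Sigma_{p,\eta}+3\eta^2\Sigma_{p,\eta}^2
\leq\Sigma_{p,\eta}^3\leq\Sigma_{p,0}^{\,6\eta^2}.
\]

Altogether $\Sigma=\Sigma_{m,\eta}$ is at most $C^{(6\eta^2)^{m+1}}$.
Finally,
\[
W(P)\leq\eta\Sigma\,(1+\eta+\Sigma+W)+\Sigma\leq\Sigma^3,
\]
and $C\leq W^5$.
\end{proof}

Goals of grade $m+1$ own no goals. Starting from $W=\eta$ and applying
Proposition~\ref{pr:weight} $m+1$ times, we get the following.

\begin{cor}\label{cor:weight}
The total weight of all goals is at most
$\eta^{\left(15(6\eta^2)^{m+1}\right)^{m+1}}=2^{2^{\poly(n)}}$.
\end{cor}

\subsubsection*{Counting items}

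\begin{prop}\label{pr:items}
The number of items, and the length of each stack, are at most
$2^{2^{\poly(n)}}$.
\end{prop}

\begin{proof}
Call a stack \emph{stored} if it is the floor of the root, an initial
stack, or the stack of an equation or of its result. By
Corollary~\ref{cor:weight} and Proposition~\ref{pr:shape}(a), the number
and the lengths of stored stacks are doubly exponential.

We claim that each stack in an item has the shape
$\rho_k\cdots\rho_1\rho_0$. Here $\rho_0$ is a suffix of a stored stack.
For $j\geq1$, $\rho_j$ is a nonempty suffix of the word of stack symbols
in the result of an equation $e_j$, and the ranks of $e_1,\dots,e_k$
strictly increase.

This shape passes to suffixes, so only the lift of the result of an
equation needs checking. If the calling stack has $k\geq1$, its top
piece lies in $\rho_k$ and has rank at least that of $e_k$. The called
goal has the rank of this piece, and its equations have greater ranks.
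This proves the claim.

There are at most $(m+1)^2(\eta+1)$ ranks, so $k$ is exponential. Hence
the stacks have doubly exponential length and number. The numbers of
goals, forms, leaves and tags are at most doubly exponential as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $N=2^{2^{\poly(n)}}$ bound the number of items. The procedure
terminates after processing at most $N$ items. By
Lemmas~\ref{lem:sound} and~\ref{lem:compl}, its output is $d_0$.

An item added while the current time is $t$ gets a time at most
$2t+\eta$, since the time of a result and the delay of a call are both
at most $t$. So all times are at most $2^N\eta$. This proves the triply
exponential bound on a finite $d_0$, and shows that times written in
binary have doubly exponential length.

Each processed item creates at most one call, one goal and one result,
so at most $N^2$ results are lifted. Each rule application and each lift
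takes time polynomial in $N$ and in the doubly exponential sizes of the
objects involved. The total time is $2^{2^{\poly(n)}}$.
\end{proof}

\subsection*{Conclusions}

The upper bound for dpda equivalence drops from TOWER to 2-EXPTIME. We
have not shown that this is optimal, and we have no new lower bound. The
rules $A_0(x_1)\xrightarrow{a}x_1$ and
$A_{k+1}(x_1)\xrightarrow{a}A_k(A_k(x_1))$ show that shortest separating
words can be exponentially long. Whether exponential length always
suffices, and whether the problem is in P, remain open. Our analysis
does not reach a single exponential, because the number of goals may be
squared at each major rank and multiplied at each of the exponentially
many minor ranks.

\end{document}
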